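\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tp}{\mathbb{P}}
\newcommand{\te}{\mathbb{E}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\title{Random Young Tableaux in Any Dimension: Limit shape, enumeration, and fluctuations, with an application to linear extensions of the grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large random standard Young tableaux in the plane have deterministic limit shapes. The known proofs use hook formulas, representation theory or dimers, none of which is available in dimension three or higher. We prove that the limit shape exists in every dimension and for every asymptotic shape of the diagram. It is the unique maximizer of an entropy functional. For a diagram with $N$ cells, a deviation of size $\epsilon$ from it in mean absolute value has probability at most $\exp\{-(3\epsilon^2-o(1))N\}$. We also show that the grid $[n]^d$ has $\exp\{n^d((d-1)\log n+c_d+o(1))\}$ linear extensions for a constant $c_d$, and that the normalized entries of a random extension fluctuate by $O(n^{-d/(d+1)})$ on average. For $d\ge3$ we give a lower bound of order $n^{-1}$ on these fluctuations, and we leave the exact order open.
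\end{abstract}

\section{Introduction}\label{sec: intro}

A linear extension of a finite partially ordered set is a ranking of its elements that respects the order. Counting linear extensions and describing a typical one are basic questions in sorting, in ranking from partial information, and in enumerative combinatorics \cite{chan2023,kahn1995}. For a Young diagram in the plane, linear extensions are standard Young tableaux, and both questions have precise asymptotic answers \cite{biane1998,pittel2007}. In particular, the rescaled entries of a large random tableau concentrate around a deterministic surface.

Much less is known in higher dimensions. No product formula is known for the number of solid standard Young tableaux, even for a cube \cite{ekhad2012}, and the exact tools behind the planar results are missing. To the best of our knowledge, it has been open for every $d\ge3$ whether a random linear extension of $[n]^d$ has a limit shape.

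We study the following model. Order $\R^d$ coordinatewise and let $P$ be a finite subset of $\Z^d$ with $N$ elements. A \emph{tableau} of shape $P$ is an order-preserving bijection $T:P\to[N]$, and $e(P)$ is the number of tableaux. We take a sequence of shapes $P_n$ such that $P_n/n$ approaches a domain $\Omega$, and we draw $T$ uniformly at random. We want to find the asymptotic behavior of the array $(T_v/N)_{v\in P_n}$ and of $e(P_n)$.

\subsection{Related works}

The study of limit shapes for Young diagrams goes back to \cite{logan1977,vershik1977}. For tableaux of a prescribed planar shape, a limit surface follows from the work of Biane \cite{biane1998}, and Pittel and Romik \cite{pittel2007} computed it for squares and rectangles. Sun \cite{sun2018} treated planar skew shapes through the bead model. Morales, Pak and Tassy \cite{morales2022} obtained the asymptotic number of tableaux of such shapes through weighted lozenge tilings. These results are more explicit than ours, but they are confined to the plane. For general posets, the entropy bounds of Kahn and Kim \cite{kahn1995} determine $e(P)$ up to a factor exponential in $N$, which leaves the constant $c_d$ undetermined.

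A second line of work proves variational principles for random surfaces. It includes Cohn, Kenyon and Propp \cite{cohn2001} for domino tilings, Sheffield \cite{sheffield2005} for isotropic or Lipschitz convex potentials, and Lammers and Tassy \cite{lammers2024} for Lipschitz surfaces. We follow their general scheme of cutting a profile into nearly affine pieces. We glue the pieces with cutoff functions, as Koteck\'y and Luckhaus \cite{kotecky2014} do for gradient models. Our setting has two additional difficulties.
\begin{enumerate}[(i)]
\item The constraint on each increment is hard and one-sided. Profiles can jump, and their slopes can be zero or arbitrarily large.
\item Uniqueness of the limit shape is usually deduced from strict concavity of the entropy, which is proved by an exact formula or by cluster swapping \cite{sheffield2005}. We avoid this step by using the fact that all tableaux of a given shape have the same set of entries.
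\end{enumerate}
Our fluctuation bound combines the same fact with the FKG inequality, whose use for linear extensions is classical \cite{shepp1982}.

\subsection{An example: linear extensions of the grid}\label{subsec: example}

Take $P_n=[n]^d$. Theorems \ref{thm: count} and \ref{thm: shape} give a constant $c_d$ and a monotone function $h_d$ on $(0,1)^d$ such that
\[
\log e([n]^d)=n^d\big((d-1)\log n+c_d+o(1)\big),\qquad
\frac{T_{\lfloor nz\rfloor}}{n^d}\overset{\tp}{\to}h_d(z)\quad\text{for almost every }z.
\]
For $d=2$, the hook formula gives $c_2=\frac12-2\log2$, and $h_2$ is the surface of \cite{pittel2007}. For $d=3$, Theorem \ref{thm: fluct} shows that an entry deviates from its mean by between $cn^2$ and $Cn^{9/4}$ on average, while the entries range up to $n^3$.

\subsection{Organization of this paper}

Section \ref{sec: theory} defines the entropy functional and states the results on enumeration, the limit shape and fluctuations. Section \ref{sec: discussion} lists the questions that we do not resolve. All proofs are in the appendix.

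\subsection{Notations}

We write $[n]=\{1,\ldots,n\}$, and $\one$ is the all-ones vector. A function on a subset of $\R^d$ is \emph{monotone} if $h(z)\le h(z')$ whenever $z\le z'$. The Lebesgue measure of a subset of $\R^d$ is denoted by $|\cdot|$, and that of a set of arrays by $\vol$. For a cube $Q$, we write $\lambda Q$ for the concentric cube whose side is $\lambda$ times as long. We set $\log0=-\infty$, and $N$ is the number of elements of the shape under consideration.

Let $\mH$ be the set of monotone functions $\R^d\to[0,1]$. For functions $f,h$ and an array $x\in\R^{P_n}$, put
\[
\langle f\rangle=\frac1{|\Omega|}\int_\Omega f,\qquad \|f\|=\langle|f|\rangle,\qquad
D_n(x,h)=\frac1N\sum_{v\in P_n}|x_v-h(v/n)|.
\]
We give $\mH$ the pseudometric $\|h-h'\|$.

\section{Methods and theories}\label{sec: theory}

\subsection{Entropy and enumeration}

The dimension $d\ge2$ is fixed, and the shapes converge in the following sense.

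\begin{assumption}\label{asmp}
There are $R>0$ and a nonempty open set $\Omega\subseteq(0,R)^d$ such that $P_n\subseteq\Z^d\cap[0,Rn]^d$ and:
\begin{enumerate}[(i)]
\item for each compact $F\subseteq\Omega$ and all large $n$, every $v\in\Z^d$ with $v/n\in F$ lies in $P_n$;
\item $N/n^d\to|\Omega|$.
\end{enumerate}
\end{assumption}

This covers boxes and $d$-dimensional Young diagrams and skew diagrams with a bounded limiting shape. No regularity of the boundary is required.

We work with the order polytope
\[
\mO(P)=\{x\in[0,1]^P: x\text{ is monotone}\},
\]
whose volume is $e(P)/N!$ \cite{stanley1986}. Increments of a typical point of $\mO(P_n)$ are expected to have order $1/n$, so we multiply volumes by $n^N$. To measure the entropy of a slope $p\in[0,\infty)^d$, let
\[
A_L(p,\delta)=\big\{y\in\R^{[L]^d}: y\text{ is monotone and }|y_v-p\cdot v|\le\delta L\text{ for all }v\big\},
\]
and define
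\begin{equation}\label{eq: sigma}
\sigma_\delta(p)=\limsup_{L\to\infty}L^{-d}\log\vol A_L(p,\delta),\qquad \sigma(p)=\inf_{\delta>0}\sigma_\delta(p).
\end{equation}
A monotone real function on $\R^d$ is measurable and Fr\'echet differentiable almost everywhere \cite{chabrillac1987}. We may therefore set
\[
S(h)=\langle\sigma(\nabla h)\rangle,\qquad h\in\mH.
\]
Lemma \ref{lem: sigma} shows that $S(h)$ is well defined in $[-\infty,\infty)$. Finally, let
\[
s_n(h,\epsilon)=\frac1N\log\Big(n^N\vol\{x\in\mO(P_n):D_n(x,h)<\epsilon\}\Big).
\]

\begin{theorem}[Entropy of a profile]\label{thm: entropy}
Under Assumption \ref{asmp}, every $h\in\mH$ satisfies
\[
\lim_{\epsilon\downarrow0}\limsup_{n\to\infty}s_n(h,\epsilon)=\lim_{\epsilon\downarrow0}\liminf_{n\to\infty}s_n(h,\epsilon)=S(h).
\]
Moreover, $\sigma$ is concave.
\end{theorem}

Combining this with compactness of $\mH$ gives the number of tableaux.

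\begin{theorem}[Number of tableaux]\label{thm: count}
Under Assumption \ref{asmp}, $S$ attains a finite maximum $S^*$ on $\mH$, and
\[
\log e(P_n)=N\Big(\log\frac Nn+S^*-1+o(1)\Big).
\]
\end{theorem}

\subsection{The limit shape}

It remains to rule out several maximizers. The idea is short. The pointwise maximum and minimum of two profiles have the same total entropy as the profiles themselves. So if $h$ and $h'$ are maximizers, then $h\vee h'$ and $h\wedge h'$ are maximizers too. On the other hand, the entries of every tableau are $1,\ldots,N$, which forces each maximizer to have average $1/2$. Hence $h\vee h'$ and $h\wedge h'$ have the same average, and $h=h'$ almost everywhere. The next theorem is a quantitative version.

\begin{theorem}[Limit shape]\label{thm: shape}
Under Assumption \ref{asmp}, let $h^*$ be a maximizer of $S$ and let $T$ be a uniformly random tableau of shape $P_n$.
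\begin{enumerate}[(i)]
\item For every $h\in\mH$, we have $S(h)\le S^*-3\|h-h^*\|^2$. In particular, $h^*$ is unique up to a null subset of $\Omega$.
\item For every $\epsilon>0$,
\[
\limsup_{n\to\infty}\frac1N\log\tp\big(D_n(T/N,h^*)\ge\epsilon\big)\le-3\epsilon^2.
\]
\item If $h^*$ is continuous at $z\in\Omega$, which holds for almost every $z$, then $T_{\lfloor nz\rfloor}/N\to h^*(z)$ in probability.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $3$ does not depend on $d$ or $\Omega$. The value $S^*$ and the function $h^*$ depend only on $\Omega$, and not on the approximating sequence $P_n$.
\end{remark}

\subsection{Fluctuations}

Our last result is non-asymptotic. Call $P\subseteq\Z^d$ a \emph{skew shape} if $u,w\in P$, $v\in\Z^d$ and $u\le v\le w$ imply $v\in P$.

\begin{theorem}[Upper and lower bounds of the fluctuations]\label{thm: fluct}
Let $P\subseteq[n]^d$ be a skew shape, let $T$ be a uniformly random tableau of shape $P$, and set
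\[
\Delta(P)=\frac1{n^d}\sum_{v\in P}\frac{\te|T_v-\te T_v|}{N+1}.
\]
Then
\[
\Delta(P)\le(6d\,2^d+1)\,n^{-d/(d+1)},\qquad \Delta([n]^d)\ge\frac1{2edn}-\frac1{2n^{d/2}}.
\]
\end{theorem}

\begin{remark}
For $d\ge3$, the two bounds for the grid differ by a factor of order $n^{1/(d+1)}$. The theorem controls deviations from the mean. It does not give a rate for the convergence of the mean to $h^*$.
\end{remark}

\section{Discussion}\label{sec: discussion}

We have proved that random standard Young tableaux have a limit shape in every dimension, and we have identified their number up to a factor $e^{o(N)}$ through a variational problem. The arguments use no exact formulas.

Three questions remain open. First, we do not determine the order of the fluctuations. Analogy with the Gaussian free field suggests that $\Delta([n]^d)$ has order $1/n$ for $d\ge3$, but we prove only the lower half of this prediction. Second, we do not prove that $h^*$ is continuous throughout $\Omega$. Third, we have no closed form for $\sigma$, $c_d$ or $h_d$ when $d\ge3$.

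\appendix
\section{Proofs}

Up to a null set, $\mO(P)$ is the disjoint union of $e(P)$ simplices of volume $1/N!$, one for each tableau \cite{stanley1986}. Hence a uniform point $X$ of $\mO(P)$ can be written as
\begin{equation}\label{eq: rep}
X_v=U_{(T_v)},\qquad v\in P.
\end{equation}
Here $T$ is a uniform tableau, and $U_{(1)}<\cdots<U_{(N)}$ are the order statistics of independent uniform variables $U_1,\ldots,U_N$ on $[0,1]$, independent of $T$.

For $x\in\mO(P_n)$, define $\hat x(z)=\max\{x_v:v\in P_n,\ v/n\le z\}$, with $\max\emptyset=0$. Then $\hat x\in\mH$ and $\hat x(v/n)=x_v$ on $P_n$. If $h$ is differentiable at $z$, we write $\ell_z(w)=h(z)+\nabla h(z)\cdot(w-z)$. Assumption \ref{asmp} is in force everywhere except in the proof of Theorem \ref{thm: fluct}.

\subsection{Lemmas and their proofs}

\begin{lemma}\label{lem: sigma}
The function $\sigma$ is upper semicontinuous, $\sigma(\lambda p)=\sigma(p)+\log\lambda$ for $\lambda>0$, and
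\[
\log\min_ip_i\le\sigma(p)\le1+\log\min_ip_i.
\]
For every $h\in\mH$, the positive part of $\sigma(\nabla h)$ is integrable on $\Omega$.
\end{lemma}

\begin{lemma}\label{lem: compact}
The space $\mH$ is compact. Uniformly over $h,h'\in\mH$,
\[
\frac1N\sum_{v\in P_n}|h(v/n)-h'(v/n)|=\|h-h'\|+o(1).
\]
In particular, $D_n(x,h)=\|\hat x-h\|+o(1)$ uniformly over $x\in\mO(P_n)$ and $h\in\mH$.
\end{lemma}

\begin{lemma}\label{lem: upper}
For every $h\in\mH$, we have $\lim_{\epsilon\downarrow0}\limsup_ns_n(h,\epsilon)\le S(h)$.
\end{lemma}

\begin{lemma}\label{lem: lower}
For every $h\in\mH$ and $\epsilon>0$, we have $\liminf_ns_n(h,\epsilon)\ge S(h)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem: sigma}]
If $\|p'-p\|_1\le\delta/2$, then $A_L(p',\delta/2)\subseteq A_L(p,\delta)$, so $\sigma(p')\le\sigma_\delta(p)$. This gives upper semicontinuity. The scaling relation follows from $A_L(\lambda p,\lambda\delta)=\lambda A_L(p,\delta)$.

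For large $L$, every array with $0\le y_v-p\cdot v\le\min_ip_i$ for all $v$ belongs to $A_L(p,\delta)$. This proves the lower bound. For the upper bound, restrict $y\in A_L(p,\delta)$ to a line in direction $i$. The restriction is a nondecreasing sequence of length $L$ in a prescribed interval of length $(p_i+2\delta)L$. Such sequences have volume $((p_i+2\delta)L)^L/L!\le(e(p_i+2\delta))^L$. Multiplying over the $L^{d-1}$ lines gives $\sigma_\delta(p)\le1+\log(p_i+2\delta)$.

Finally, $\sigma(\nabla h)\le1+\log\partial_1h\le\partial_1h$. The integral of $\partial_1h$ along any line in direction $1$ is at most $1$, so $\int_\Omega\partial_1h\le R^{d-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: compact}]
Given a sequence $h_k$ in $\mH$, pass to a subsequence that converges at every rational point. Let $h(z)$ be the supremum of $\lim_kh_k(q)$ over rational $q$ that are strictly smaller than $z$ in each coordinate. Then $h\in\mH$. By monotonicity, $h_k\to h$ at every continuity point of $h$, and hence almost everywhere. Bounded convergence gives $\|h_k-h\|\to0$.

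Let $\Omega_n$ be the union of the cells $(v+[0,1)^d)/n$ over $v\in P_n$. By Assumption \ref{asmp}, each point of $\Omega$ eventually lies in $\Omega_n$, and $|\Omega_n|\to|\Omega|$. Thus the symmetric difference of $\Omega_n$ and $\Omega$ has measure $o(1)$. On the cell of $v$,
\[
0\le h(z)-h(v/n)\le h((v+\one)/n)-h(v/n).
\]
The right side sums to at most $1$ along each lattice line in direction $\one$, and $O(n^{d-1})$ such lines meet $P_n$. Replacing $h$ and $h'$ by their values at the lower corners of the cells therefore changes $\int_{\Omega_n}|h-h'|$ by $O(1/n)$, uniformly in $h$ and $h'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: upper}]
Fix $M,\eta>0$ and put $G=\max\{\sigma(\nabla h),-M\}$, which is integrable on $\Omega$.

\medskip\noindent\underline{\textbf{Step 1:}} Choose cubes on which $h$ is nearly affine.

Almost every $z\in\Omega$ is both a point of differentiability of $h$ and a Lebesgue point of $G$. For such $z$, choose $\delta=\delta(z)\in(0,1)$ with $\sigma_\delta(\nabla h(z))<G(z)+\eta$. Every closed cube $Q$ centered at $z$ with sufficiently small side $r$ satisfies
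\begin{equation}\label{eq: cubes}
3Q\subseteq\Omega,\qquad |h-\ell_z|\le\delta r/8\ \text{ on }3Q,\qquad G(z)|Q|\le\int_Q(G+\eta).
\end{equation}
By the Vitali covering theorem, there are finitely many disjoint cubes $Q_j$ of this kind for which $\kappa=|\Omega|-\sum_j|Q_j|$ is positive and as small as we wish.

\medskip\noindent\underline{\textbf{Step 2:}} Bound the volume contributed by one cube.

Fix one of these cubes, drop its index, and put $p=\nabla h(z)$. We claim that if $\epsilon$ is small, $n$ is large and $x\in\mO(P_n)$ has $D_n(x,h)<\epsilon$, then
\begin{equation}\label{eq: sup}
|x_v-\ell_z(v/n)|\le\delta r/2\qquad\text{whenever }v/n\in Q.
\end{equation}
Suppose that $x_v>\ell_z(v/n)+\delta r/2$, and let $\theta=\delta/(8+8\|p\|_1)$. Each lattice point $u\in v+[0,\theta rn]^d$ has $u/n\in3Q$, so it lies in $P_n$. It satisfies
\[
x_u\ge x_v\ge\ell_z(u/n)+3\delta r/8\ge h(u/n)+\delta r/4.
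\]
There are at least $(\theta rn)^d$ such points. Hence $D_n(x,h)$ is at least a positive constant independent of $n$, which is impossible for small $\epsilon$. A downward deviation is excluded in the same way, using $v-[0,\theta rn]^d$. This proves \eqref{eq: sup}.

The set $\{v:v/n\in Q\}$ contains a lattice box $b+[L]^d$ with $L=\lfloor rn\rfloor$. By \eqref{eq: sup}, the array $y_v=n(x_{b+v}-\ell_z(b/n))$ belongs to $A_L(p,\delta)$. For large $n$, the possible restrictions of $nx$ to this box thus have volume at most $\exp\{L^d(G(z)+\eta)\}$.

\medskip\noindent\underline{\textbf{Step 3:}} Bound the volume contributed by the other sites.

There are $m=(\kappa+o(1))n^d$ sites of $P_n$ outside the boxes. They lie on $J\le(Rn+1)^{d-1}$ lines in direction $1$, with $m_1,\ldots,m_J$ sites on these lines. On each line the values of $nx$ are ordered and lie in $[0,n]$. By concavity of $t\mapsto t\log(en/t)$, the logarithm of their volume is at most
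\[
\sum_{i=1}^J\log\frac{n^{m_i}}{m_i!}\le\sum_{i=1}^Jm_i\log\frac{en}{m_i}\le m\log\frac{enJ}{m}\le n^d\Big(\kappa\log\frac{eR^{d-1}}{\kappa}+o(1)\Big).
\]

Multiplying the bounds of Steps 2 and 3 and using \eqref{eq: cubes}, we get
\[
|\Omega|\lim_{\epsilon\downarrow0}\limsup_ns_n(h,\epsilon)\le\int_{\bigcup_jQ_j}(G+2\eta)+\kappa\log\frac{eR^{d-1}}{\kappa}.
\]
Let $\kappa\to0$, then $\eta\to0$, and finally $M\to\infty$. The last limit is justified by monotone convergence, also when $S(h)=-\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: lower}]
We may assume that $S(h)>-\infty$, so that $G=\sigma(\nabla h)$ is integrable on $\Omega$. Fix $\tau\in(0,1/2)$ and put $\delta=\tau^2/2$. By the Vitali covering theorem, there are finitely many disjoint closed cubes $Q_j$, with centers $z_j$ and sides $r_j$, which cover all of $\Omega$ except a set of measure at most $\tau$ and satisfy
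\begin{equation}\label{eq: cubes2}
3Q_j\subseteq\Omega,\qquad |h-\ell_{z_j}|\le\delta r_j\ \text{ on }3Q_j,\qquad G(z_j)|Q_j|\ge\int_{Q_j}(G-\tau).
\end{equation}
An \emph{edge} is a pair $v\le v'$ of nearest neighbors in $\Z^d$.

\medskip\noindent\underline{\textbf{Step 1:}} Make the profile exactly affine inside each cube.

Define
\[
\chi_j(w)=\min\Big\{1,\frac{2\,\mathrm{dist}_\infty(w,Q_j^c)}{\tau r_j}\Big\},\qquad g=h+\sum_j\chi_j(\ell_{z_j}-h).
\]
Then $|g-h|\le\delta R$ everywhere, and $g=\ell_{z_j}$ on $(1-\tau)Q_j$. We claim that for large $n$, every edge satisfies
\begin{equation}\label{eq: macro}
n\big(g(v'/n)-g(v/n)\big)\ge-\tau.
\end{equation}
Write $w=v/n$ and $w'=v'/n$. If neither point lies in a cube, the claim follows from monotonicity of $h$. Otherwise, for large $n$, the pair meets exactly one cube $Q_j$ and is contained in $3Q_j$. With $\chi=\chi_j$ and $\ell=\ell_{z_j}$,
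\begin{align*}
g(w')-g(w)={}&(1-\chi(w'))(h(w')-h(w))+\chi(w')(\ell(w')-\ell(w))\\
&+(\chi(w')-\chi(w))(\ell(w)-h(w)).
\end{align*}
The first two terms are nonnegative. The third has absolute value at most $2\delta/(\tau n)=\tau/n$.

\medskip\noindent\underline{\textbf{Step 2:}} Insert microscopic fluctuations.

Let $p^{(j)}=\nabla h(z_j)$. Since $\sigma_\delta\ge\sigma$, we can fix an integer $L_j\ge1/\tau$, independent of $n$, with
\begin{equation}\label{eq: goodL}
\vol A_{L_j}(p^{(j)},\delta)\ge\exp\{L_j^d(G(z_j)-\tau)\}.
\end{equation}
Pack disjoint translates of $[L_j]^d$ into $\{v:v/n\in(1-\tau)Q_j\}$ so that they cover $((1-\tau)^d|Q_j|+o(1))n^d$ sites. We call these translates \emph{tiles}. For large $n$ they are contained in $P_n$. On $[L_j]^d$, define
\[
\varphi_j(v)=\min\Big\{1,\frac{\mathrm{dist}_\infty(v,\Z^d\setminus[L_j]^d)}{\tau L_j}\Big\}>0.
\]
At most $2dL_j^{d-1}$ sites lie at any given distance from the complement, so
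\begin{equation}\label{eq: jacobian}
\sum_{v\in[L_j]^d}\log\frac1{\varphi_j(v)}\le2dL_j^{d-1}\int_0^{\tau L_j}\log\frac{\tau L_j}{t}\,dt=2d\tau L_j^d.
\end{equation}

We now build an array $\xi$ on $\Z^d$. For each tile $b+[L_j]^d$ separately, choose any $y\in A_{L_j}(p^{(j)},\delta)$ and set
\[
\xi_{b+v}=\varphi_j(v)\,(y_v-p^{(j)}\cdot v).
\]
At each of the $m$ remaining sites of $P_n$, choose any value in $[-\tau/2,\tau/2]$. Set $\xi=0$ off $P_n$.

We check that the array $ng(\cdot/n)+\xi$ has increment at least $-2\tau$ along every edge. For an edge in direction $i$ inside a tile, the increment, written in the coordinates of the tile, is
\[
(1-\varphi_j(v'))p^{(j)}_i+\varphi_j(v')(y_{v'}-y_v)+(\varphi_j(v')-\varphi_j(v))(y_v-p^{(j)}\cdot v)\ge-\delta/\tau=-\tau/2.
\]
For any other edge, each endpoint lies either outside the tiles or on the boundary of a tile, where $\varphi_j=1/(\tau L_j)$. In both cases $|\xi|\le\tau/2$ there, and \eqref{eq: macro} gives the bound.

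\medskip\noindent\underline{\textbf{Step 3:}} Restore monotonicity and compute the volume.

By Step 2, the array
\[
a_v=g(v/n)+\frac{\xi_v+2\tau\,\one\cdot v}{n}
\]
is monotone on $\Z^d$, and hence on $P_n$. Put $c=(2d+1)R$. Since $\xi$ is bounded independently of $n$, we have $|a_v-h(v/n)|\le c\tau$ on $P_n$ for large $n$. Consequently
\[
x_v=\frac{a_v+c\tau}{1+2c\tau},\qquad v\in P_n,
\]
defines a point of $\mO(P_n)$ with $D_n(x,h)\le2c\tau$. Take $\tau$ small enough that $2c\tau<\epsilon$.

The map from the choices in Step 2 to $nx$ is affine, with a diagonal linear part. Its determinant is $(1+2c\tau)^{-N}$ times the product of the cutoffs $\varphi_j(v)$ over all tiles. Also $m\le((1+d|\Omega|)\tau+o(1))n^d$. Thus \eqref{eq: cubes2}, \eqref{eq: goodL} and \eqref{eq: jacobian} give
\begin{align*}
|\Omega|\liminf_ns_n(h,\epsilon)\ge{}&(1-\tau)^d\int_{\bigcup_jQ_j}\big(G-(2d+2)\tau\big)\\
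&+(1+d|\Omega|)\tau\log\tau-|\Omega|\log(1+2c\tau).
\end{align*}
Since $G$ is integrable, the right side tends to $\int_\Omega G$ as $\tau\to0$.
\end{proof}

\subsection{Proofs of theorems}

\begin{proof}[Proof of Theorem \ref{thm: entropy}]
The two equalities follow from Lemmas \ref{lem: upper} and \ref{lem: lower}. For concavity, take $P_n=[n]^d$ and $\Omega=(0,1)^d$. For $p\ge0$ with $\|p\|_1\le1$, let $h_p$ be the truncation of $z\mapsto p\cdot z$ to $[0,1]$. It is linear on $[0,1]^d$, so $S(h_p)=\sigma(p)$. The convex sets $B(p)=\{x\in\mO(P_n):D_n(x,h_p)<\epsilon\}$ satisfy
\[
(1-t)B(p)+tB(q)\subseteq B((1-t)p+tq),\qquad 0<t<1.
\]
By the Brunn--Minkowski inequality, $s_n(h_p,\epsilon)$ is concave in $p$. Taking $\liminf_n$ and then $\epsilon\downarrow0$ shows that $\sigma$ is concave on $\{p\ge0:\|p\|_1\le1\}$. The scaling relation of Lemma \ref{lem: sigma} extends this to $[0,\infty)^d$.
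\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: count}]
If $\|h'-h\|<\epsilon/2$, then Lemma \ref{lem: compact} gives $s_n(h',\epsilon/2)\le s_n(h,\epsilon)$ for large $n$. By Lemma \ref{lem: lower}, $S(h')\le\limsup_ns_n(h,\epsilon)$. Together with Lemma \ref{lem: upper}, this shows that $S$ is upper semicontinuous. It therefore attains its maximum on the compact space $\mH$. The maximum is finite by Lemma \ref{lem: sigma}, because a profile that is affine on $\Omega$ with positive slopes has $S>-\infty$.

Let $\mathcal F\subseteq\mH$ be closed and let $s>\sup_{\mathcal F}S$. For each $h\in\mathcal F$, choose $\epsilon_h>0$ with $\limsup_ns_n(h,\epsilon_h)<s$. Finitely many of the balls with center $h$ and radius $\epsilon_h/2$ cover $\mathcal F$. By Lemma \ref{lem: compact}, for large $n$, every $x\in\mO(P_n)$ with $\hat x\in\mathcal F$ satisfies $D_n(x,h)<\epsilon_h$ for one of their centers. Hence
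\begin{equation}\label{eq: closed}
\limsup_n\frac1N\log\Big(n^N\vol\{x\in\mO(P_n):\hat x\in\mathcal F\}\Big)\le\sup_{\mathcal F}S.
\end{equation}
Taking $\mathcal F=\mH$, and applying Lemma \ref{lem: lower} to a maximizer, we obtain
\begin{equation}\label{eq: total}
\frac1N\log\big(n^N\vol\,\mO(P_n)\big)\to S^*.
\end{equation}
The result follows from $e(P_n)=N!\,\vol\,\mO(P_n)$ and Stirling's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: shape}]
\underline{\textbf{Step 1:}} We show that every $h\in\mH$ satisfies
\begin{equation}\label{eq: mean}
S(h)\le S^*-6\big(\langle h\rangle-\tfrac12\big)^2.
\end{equation}
By \eqref{eq: rep}, $\sum_vX_v=\sum_iU_i$. Since $\te e^{\lambda(U_1-1/2)}=\sinh(\lambda/2)/(\lambda/2)\le e^{\lambda^2/24}$, the Chernoff bound gives
\[
\tp\Big(\Big|\frac1N\sum_vX_v-\frac12\Big|\ge t\Big)\le2e^{-6Nt^2},\qquad t\ge0.
\]
For large $n$, Lemma \ref{lem: compact} with $h'=0$ shows that $D_n(X,h)<\epsilon$ implies $|N^{-1}\sum_vX_v-\langle h\rangle|\le2\epsilon$. By \eqref{eq: total},
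\[
\limsup_ns_n(h,\epsilon)\le S^*-6\big(|\langle h\rangle-\tfrac12|-2\epsilon\big)_+^2.
\]
Letting $\epsilon\downarrow0$ and using Theorem \ref{thm: entropy} proves \eqref{eq: mean}. In particular, $\langle h^*\rangle=1/2$.

\medskip\noindent\underline{\textbf{Step 2:}} We prove (i).

The functions $h\vee h^*$ and $h\wedge h^*$ belong to $\mH$. Consider a point $z$ at which they are differentiable, as are $h$ and $h^*$. If $h(z)\ne h^*(z)$, the same strict inequality holds near $z$. Then the gradients of $h\vee h^*$ and $h\wedge h^*$ are those of $h$ and $h^*$ in some order. If $h(z)=h^*(z)$, then each of
\[
(h\vee h^*)-h,\qquad (h\vee h^*)-h^*,\qquad h-(h\wedge h^*)
\]
is nonnegative and vanishes at $z$, so all four gradients agree. Almost every $z$ falls under one of these cases, and therefore
\[
S(h)+S(h^*)=S(h\vee h^*)+S(h\wedge h^*).
\]
Put $\alpha=\langle(h-h^*)_+\rangle$ and $\beta=\langle(h^*-h)_+\rangle$. The averages of $h\vee h^*$ and $h\wedge h^*$ are $1/2+\alpha$ and $1/2-\beta$. Applying \eqref{eq: mean} to both functions gives
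\[
S(h)\le S^*-6\alpha^2-6\beta^2\le S^*-3(\alpha+\beta)^2=S^*-3\|h-h^*\|^2.
\]

\medskip\noindent\underline{\textbf{Step 3:}} We prove (ii).

Fix $\eta\in(0,\epsilon/2)$. By the Glivenko--Cantelli theorem, the event $\{\max_k|U_{(k)}-k/N|\le\eta\}$ has probability at least $1/2$ for large $n$. It is independent of $T$. By \eqref{eq: rep} and Lemma \ref{lem: compact}, for large $n$,
\[
\tp\big(D_n(T/N,h^*)\ge\epsilon\big)\le2\,\tp\big(D_n(X,h^*)\ge\epsilon-\eta\big)\le2\,\tp\big(\|\hat X-h^*\|\ge\epsilon-2\eta\big).
\]
By \eqref{eq: closed}, \eqref{eq: total} and part (i), the last probability is at most $\exp\{-(3(\epsilon-2\eta)^2-o(1))N\}$. Now let $\eta\downarrow0$.

\medskip\noindent\underline{\textbf{Step 4:}} We prove (iii).

Fix $\eta>0$. Choose a closed cube $Q$ of side $r$ centered at $z$ such that $3Q\subseteq\Omega$ and $|h^*-h^*(z)|\le\eta/2$ on $3Q$. Let $v=\lfloor nz\rfloor$ with $n$ large. If $T_v/N>h^*(z)+\eta$, then $T_u/N-h^*(u/n)>\eta/2$ at every lattice point $u\in v+[0,rn]^d$. If $T_v/N<h^*(z)-\eta$, then $h^*(u/n)-T_u/N>\eta/2$ at every lattice point $u\in v-[0,rn]^d$. In either case
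\[
D_n(T/N,h^*)\ge\frac{\eta(rn)^d}{2N}.
\]
The right side is bounded away from zero, so part (ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fluct}]
Let $X$ be as in \eqref{eq: rep} and put $f_v=\te|X_v-\te X_v|$. Since $\te[X_v\mid T]=T_v/(N+1)$, Jensen's inequality gives $\Delta(P)\le n^{-d}\sum_vf_v$.

\medskip\noindent\underline{\textbf{Step 1:}} Divide the shape into blocks.

Let $L=\lceil n^{1/(d+1)}\rceil$ and $K=\lceil n/L\rceil\le2n/L$. Partition $[KL]^d$ into blocks of side $L$. Call a block \emph{full} if it is contained in $P$, and \emph{partial} if it meets $P$ but is not full. The blocks split into at most $dK^{d-1}$ diagonals of the form $B,B+L\one,B+2L\one,\ldots$. Along a diagonal, every point of a block lies below every point of each later block. This has two consequences. First, as $P$ is a skew shape, each diagonal contains at most two partial blocks. Second, writing $\omega_B=\max_{v\in B}X_v-\min_{v\in B}X_v$, we have
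\begin{equation}\label{eq: osc}
\sum_{B\text{ full}}\omega_B\le dK^{d-1}.
\end{equation}

\medskip\noindent\underline{\textbf{Step 2:}} Bound the variance of level counts.

We use the following form of the FKG inequality \cite{karlin1980}. If a probability density $\rho$ on $\R^N$ satisfies $\rho(x\vee y)\rho(x\wedge y)\ge\rho(x)\rho(y)$ for all $x,y$, then any two bounded increasing functions have nonnegative covariance under $\rho$. This applies to $X$, because $\mO(P)$ is closed under $\vee$ and $\wedge$.

For $t\in[0,1]$, let $I_v(t)$ be the indicator of $\{X_v>t\}$, and let $M_B(t)=\sum_{v\in B}I_v(t)$. The variables $I_v(t)$ have nonnegative covariances. By \eqref{eq: rep}, their sum over $P$ is binomial with variance $Nt(1-t)$. Therefore
\begin{equation}\label{eq: fkg}
\sum_{B\text{ full}}\int_0^1\var\,M_B(t)\,dt\le\int_0^1Nt(1-t)\,dt=\frac N6.
\end{equation}

\medskip\noindent\underline{\textbf{Step 3:}} Prove the upper bound.

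Let $v$ lie in a full block $B$, and let $X'$ be an independent copy of $X$. Then
\[
f_v\le\te|X_v-X_v'|=2\int_0^1\var\,I_v(t)\,dt.
\]
The difference $I_v(t)-L^{-d}M_B(t)$ has absolute value at most $1$, and it vanishes for $t$ outside an interval of length $\omega_B$. Using $\var(Y+Y')\le2\te Y^2+2\var\,Y'$, we get
\[
f_v\le4\,\te\omega_B+4L^{-2d}\int_0^1\var\,M_B(t)\,dt.
\]
Sum this over the full blocks using \eqref{eq: osc} and \eqref{eq: fkg}, and use $f_v\le1$ on the partial blocks. The result is
\[
\sum_{v\in P}f_v\le6dK^{d-1}L^d+NL^{-d}\le6d\,2^{d-1}n^{d-1}L+n^dL^{-d}.
\]
Since $n^{1/(d+1)}\le L\le2n^{1/(d+1)}$, the upper bound follows.

\medskip\noindent\underline{\textbf{Step 4:}} Prove the lower bound.

Let $P=[n]^d$. Every array with $\one\cdot v-1\le dn\,x_v\le\one\cdot v$ for all $v$ lies in $\mO(P)$, so $\vol\,\mO(P)\ge(dn)^{-N}$. The differential entropy of $X$ equals $\log\vol\,\mO(P)$ and is at most the sum of the entropies of its coordinates. Comparison with a Laplace density shows that $X_v$ has entropy at most $\log(2ef_v)$. By concavity of the logarithm,
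\[
\frac1N\sum_vf_v\ge\frac1{2edn}.
\]
Each uniform order statistic has variance at most $1/(4N)$, so $\te|X_v-T_v/(N+1)|\le1/(2\sqrt N)$. The triangle inequality now gives $\Delta([n]^d)\ge1/(2edn)-1/(2n^{d/2})$.
\end{proof}

\end{document}
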